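\documentclass[reqno,10pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem*{problem}{Optimal Lifting Problem}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{ej}[teo]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}

\title{Optimal lifting in thin groups for almost all moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if a finitely generated group $\Gamma\subseteq\SL_m(\Z)$ has connected and almost $\Q$-simple Zariski closure, then for almost all primes $q$, and almost all squarefree $q$, a ball of $\Gamma$ covers nearly all of $\Gamma \bmod q$ as soon as it has $|\Gamma \bmod q|^{1+\varepsilon}$ elements. The ball may be taken in a word metric or in a matrix norm. This solves the optimal lifting problem for these groups, thin or not, outside a set of moduli of density zero.
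\end{abstract}

\maketitle

\section{Introduction}

Strong approximation tells us that a group of integer matrices with simple Zariski closure has very large reductions modulo an integer $q$. The basic example is the surjectivity of $\SL_m(\Z)\to\SL_m(\Z/q\Z)$, but the phenomenon persists for \emph{thin} groups, which have infinite index in the integer points of their Zariski closure. It says nothing, however, about how large a matrix must be in order to represent a given residue class.

\medskip
To make this question precise, let $\Gamma\subseteq\SL_m(\Z)$ be finitely generated and write $\Gamma_q$ for its reduction mod $q$. By a \emph{length function} we mean a map $\ell:\Gamma\to[0,\infty)$ such that
$$\ell(\gamma\gamma')\le \ell(\gamma)+\ell(\gamma'),\qquad \log\|\gamma\|\ll 1+\ell(\gamma),$$
where $\|\cdot\|$ is the operator norm. The main examples are $\log\|\gamma\|$ itself and the word length with respect to a finite generating set. We put
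$$B(T)=\{\gamma\in\Gamma:\ell(\gamma)\le T\},\qquad \omega=\limsup_{T\to\infty}\frac{\log|B(T)|}{T}.$$
A ball of radius $(1-\varepsilon)\omega^{-1}\log|\Gamma_q|$ has too few elements to cover a positive proportion of $\Gamma_q$. The following problem, which goes back to Sarnak \cite{Sarnak} and was developed for lattices and for graphs by Golubev and Kamber \cite{GK1,GK2}, asks whether this is the only obstruction.

\begin{problem}
Does almost every element of $\Gamma_q$ have a lift to $\Gamma$ of length at most $(1+\varepsilon)\,\omega^{-1}\log|\Gamma_q|$?
\end{problem}

Positive answers have so far come from the arithmetic of lattices, mostly through automorphic forms. For the matrix norm, Sarnak \cite{Sarnak} treated $\SL_2(\Z)$, and $\SL_m(\Z)$ was treated by Assing and Blomer \cite{AB}, Jana and Kamber \cite{JK} and Assing, Blomer and Nelson \cite{ABN}. For a word length the problem asks for the typical distance in a Cayley graph, which Lubetzky and Peres \cite{LP} and Sardari \cite{Sardari} determined for Ramanujan graphs. For other generators of $\SL_2(\Z/p\Z)$, see the experiments of Rivin and Sardari \cite{RS}. For a general thin group these tools are not available. The expansion theorems of Bourgain and Gamburd \cite{BG} and Salehi Golsefidy and Varj\'u \cite{SV} give lifts of length $O(\log q)$, but they do not identify the constant.

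\medskip
Here we obtain the optimal constant, for all length functions and almost all moduli. Recall that a connected semisimple $\Q$-group is \emph{almost $\Q$-simple} if its Lie algebra is simple over $\Q$.

\begin{teo}\label{main}
Let $\Gamma\subseteq\SL_m(\Z)$ be a finitely generated group whose Zariski closure is connected and almost $\Q$-simple, and let $\ell$ be a length function on $\Gamma$. For every $\varepsilon>0$ there is $c>0$ such that the following holds for all but $O(X^{1-c})$ primes $q\le X$, and also for all squarefree $q$ outside a set of density zero: at least $(1-q^{-c})|\Gamma_q|$ elements of $\Gamma_q$ have a lift $\gamma\in\Gamma$ with
$$\ell(\gamma)\le(1+\varepsilon)\frac{\log|\Gamma_q|}{\omega}.$$
\end{teo}

For instance, if $\Gamma\subseteq\SL_2(\Z)$ is non-elementary with critical exponent $\delta$, the lifts have norm at most $q^{3/(2\delta)+\varepsilon}$, however small $\delta$ may be. Taking $\delta=1$ gives Sarnak's exponent $3/2$. For word lengths we get the following.

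\begin{coro}\label{graphs}
Let $\Gamma$ be as above, let $S$ be a finite symmetric generating set with growth exponent $\omega$, and let $\varepsilon>0$. For almost all primes $q$, and almost all squarefree $q$, a proportion $1-o(1)$ of the pairs of vertices of the Cayley graph of $(\Gamma_q,S)$ are at a distance between $(1-\varepsilon)\omega^{-1}\log|\Gamma_q|$ and $(1+\varepsilon)\omega^{-1}\log|\Gamma_q|$. The diameter is at most $2(1+\varepsilon)\omega^{-1}\log|\Gamma_q|$.
\end{coro}

The last assertion holds because a subset of density greater than $1/2$ in a finite group has the whole group as its square. When $S$ consists of free generators and their inverses, as with Lubotzky's matrices $\left(\begin{smallmatrix}1&\pm3\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&0\\ \pm3&1\end{smallmatrix}\right)$, the typical distance is thus asymptotically the smallest possible for a regular graph of that size and degree. We stress that the results on lattices quoted above have no exceptional set of moduli, and that we are not able to remove ours.

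\medskip
Averaging over the modulus is effective in one dimension, because an integer has few divisors. This is the principle behind Gallagher's larger sieve \cite{Gallagher}, and behind the sharp mixing time found by Eberhard and Varj\'u \cite{EV} for the Chung--Diaconis--Graham process. In a group of dimension $n$, however, counting divisors produces only about $q$ residue classes, and we need about $q^n$. A higher dimensional sieve reaches that many, provided the ball does not lie on a hypersurface of degree much below $|B(T)|^{1/n}$. Proving this is the main difficulty. The classical zero estimates on algebraic groups (see \cite{Philippon}, and \cite{Huicochea} for the noncommutative case) write a set as a product of $n$ factors and bound the degree in terms of a single factor. That costs a constant when balls grow polynomially, but it divides the exponent by $n$ when they grow exponentially. We prove a zero estimate which, for a product of $K$ factors, makes use of all but $n$ of them.

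\medskip
In \S\ref{cond} we state this estimate, Proposition \ref{zero}, together with two lemmas, and derive Theorem \ref{main} from them. The lemmas are proved in \S\ref{lemmas} and the proposition in \S\ref{proofzero}. In \S\ref{examples} we explain why some features of the statements cannot be improved, and \S\ref{further} contains further consequences and the questions left open.

\section{Reduction of Theorem \ref{main} to a zero estimate}\label{cond}

\subsection{Notation and conventions}

We fix $\Gamma$ and $\ell$ as in Theorem \ref{main}, and all constants may depend on them. We write $G\subseteq\SL_m$ for the Zariski closure of $\Gamma$, $n$ for its dimension and $\g$ for its Lie algebra over $\Q$. The only subspaces of $\g$ invariant under $\Ad(G(\Q))$ are $0$ and $\g$.

\medskip
A \emph{polynomial of degree at most $D$} is the restriction to $G$ of a polynomial of degree at most $D$ in the $m^2$ matrix entries, with rational coefficients unless we say otherwise. It is \emph{nonzero} if it does not vanish identically on $G$. These polynomials form a space of dimension $\asymp D^n$, stable under left and right translation by $G(\Q)$ and under the left invariant derivations coming from $\g$. The matrix coefficients of $\Ad$ and of the exterior powers $\wedge^i$ have degree at most $m$. By B\'ezout's theorem, a subset of $G$ cut out by polynomials of degree at most $D$ has $O(D^n)$ isolated points, and a nonzero polynomial of degree at most $D$ vanishes to order $O(D)$ at any point of $G$.

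\medskip
We write $G_q$ for the reduction of $G(\Z)$ mod $q$. For all but finitely many $p$, the closure of $G$ in affine space over $\Z_p$ is smooth, and for every $p$ the group $G(\Z_p)$ is a compact $p$-adic manifold of dimension $n$. Hence $|G_{p^k}|\ll p^{kn}$ uniformly, and
\begin{equation}\label{size}
|\Gamma_q|\le|G_q|\le q^{n+o(1)}.
\end{equation}
All measures are finitely supported probability measures. We write $\nu^{*k}$ for the law of a product of $k$ independent elements of law $\nu$, and $\mu(\gamma;q)$ for the $\mu$-measure of the residue class of $\gamma$ mod $q$.

\subsection{The three ingredients}

Our main tool says that a long random product escapes, with positive probability, from any hypersurface whose degree is a little too small to contain it for reasons of linear algebra. In order to treat composite moduli, we allow several hypersurfaces and let each depend on a residue class.

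\begin{prop}\label{zero}
For all integers $K>n$ and $r\ge1$ there are $\eta>0$ and $C\geq 1$ with the following property. Let $M\ge1$ and let $\nu$ be a measure on $G(\Z)$ such that
\begin{enumerate}[(a)]
\item every nonzero polynomial of degree at most $m$ vanishes on a set of $\nu$-measure at most $\eta$;
\item $\nu^{*k}(E)\le\eta$ whenever $K-n\le k\le K$ and $|E|\le M$.
\end{enumerate}
For each of at most $r$ indices $j$, let $d_j,D_j$ be positive integers with
$$C\,|G_{d_j}|\,D_j^n(\log 3D_j)^C\le M,$$
and for each $a\in G_{d_j}$ let $P_{j,a}$ be a nonzero polynomial of degree at most $D_j$. Then
$$\nu^{*K}\{\gamma: P_{j,\gamma\bmod d_j}(\gamma)\neq0\text{ for all }j\}\ge\eta.$$
\end{prop}

The first lemma supplies measures to which the proposition applies.

\begin{lema}\label{blocks}
For every integer $K\ge1$ and every $\eta>0$ there is $C\ge2$ such that, for each $t\ge C$, some measure $\nu$ on $B(t+C)$ satisfies condition (a) above and
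$$\nu^{*k}(E)\le\frac{\eta}{2}+|E|\left(\frac{t^C}{|B(t)|}\right)^k$$
for all $1\le k\le K$ and all finite sets $E$.
\end{lema}

The second lemma says that, away from one hypersurface, any measure is well spread modulo most primes.

\begin{lema}\label{sieve}
Let $0<\delta,\theta<1$ and let $Y$ be an integer, sufficiently large in terms of $\delta$ and $\theta$. Let $\mu$ be a measure on $G(\Z)$ supported on matrices of norm at most $H\ge2$. Then there is a nonzero polynomial $P$ of degree at most $Y/\delta$ such that
$$\mu\{\gamma:P(\gamma)\ne0,\ \mu(\gamma;p)\ge Y^{-n+\theta}\}\le3\delta$$
for all but $O_{\delta,\theta}(Y^{1-\theta/n}\log H)$ primes $p$.
\end{lema}

\subsection{The deduction}

We first check that $0<\omega<\infty$ and that
\begin{equation}\label{growth}
|B(T)|=e^{(\omega+o(1))T}.
\end{equation}
Finiteness follows from the bound on $\log\|\gamma\|$, and positivity from the fact that $\Gamma$ contains a nonabelian free group \cite{Tits}. Put $g(t)=t^{-1}\log|B(t)|$. Applying Lemma \ref{blocks} with $E$ the support of $\nu^{*k}$, we obtain
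$$g(k(t+C))\ge g(t)-O(t^{-1}\log t)\qquad(k=2,3).$$
Start from a large $t_0$ with $g(t_0)$ close to $\omega$ and iterate. The total loss is $O(t_0^{-1}\log t_0)$, and for all $a,b\ge0$ we reach a radius between $2^a3^bt_0$ and $2^a3^b(t_0+2C)$. The ratio of consecutive integers of the form $2^a3^b$ tends to $1$ and $|B(T)|$ is nondecreasing, so \eqref{growth} follows.

\medskip
Next we show that a ball of nearly the critical radius occupies nearly the right number of residue classes.

\begin{teo}\label{volume}
For every $0<\varepsilon<1$ there is $c>0$ such that the ball $B((n/\omega+\varepsilon)\log q)$ occupies at least $q^{n-\varepsilon}$ residue classes mod $q$, for all but $O(X^{1-c})$ primes $q\le X$ and for all integers $q$ outside a set of density zero.
\end{teo}

\begin{proof}[Proof assuming Proposition \ref{zero} and Lemmas \ref{blocks} and \ref{sieve}]
It is enough to consider $X/2<q\le X$ with $X$ large. Put $\theta=\varepsilon/(n+2)$ and $T=(n/\omega+\varepsilon/2)\log X$, and fix $K$ with
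$$(1-n/K)(n+\varepsilon\omega/2)>n.$$
Fix also $0<\tau\le1/2$, let $r=\lfloor1/\tau\rfloor$, take $\eta<1$ from Proposition \ref{zero} and set $\delta=\eta/8r$. Let $\nu$ be given by Lemma \ref{blocks} with $t+C=T/K$, and put $\mu=\nu^{*K}$. Then $\mu$ is supported on $B(T)$, whose elements have norm $X^{O(1)}$. By \eqref{growth} and the choice of $K$, conditions (a) and (b) hold with $M=X^{n+c_0}$ for some $c_0>0$.

\medskip
Let $d\le X$ be a positive integer and $Y>X^\tau$ a power of $2$. For each $a\in G_d$ of positive measure, apply Lemma \ref{sieve} to $\mu$ conditioned on the class $a$, and call the resulting polynomial $P_{d,Y,a}$. For the other classes put $P_{d,Y,a}=1$. We say that a prime $p\in(Y/2,Y]$ with $p\nmid d$ is \emph{bad for $d$} if
\begin{equation}\label{bad}
\mu\{\gamma:P_{d,Y,\gamma\bmod d}(\gamma)\ne0,\ \mu(\gamma;dp)\ge Y^{-n+\theta}\mu(\gamma;d)\}>4\delta.
\end{equation}
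In that case, the classes $a$ for which $p$ is one of the exceptional primes of Lemma \ref{sieve} have total measure greater than $\delta$. Averaging over $a$, we see that $O(Y^{1-\theta/n}\log X)$ primes in $(Y/2,Y]$ are bad for $d$, uniformly in $d$.

\medskip
Write $q=q_0p_1\cdots p_s$, where $q_0$ has no prime factor above $X^\tau$ and $X^\tau<p_1\le\dots\le p_s$ are primes. Thus $s\le r$. Put $d_j=p_1\cdots p_{j-1}$, and let $Y_j$ be the power of $2$ with $Y_j/2<p_j\le Y_j$. Suppose that
\begin{equation}\label{good}
q_0\le X^\theta,\qquad\text{the $p_j$ are distinct},\qquad\text{no $p_j$ is bad for $d_j$.}
\end{equation}
With $D_j=\lceil Y_j/\delta\rceil$ we have $|G_{d_j}|D_j^n\le X^{n+o(1)}$ by \eqref{size}. So Proposition \ref{zero} applies to the polynomials $P_{d_j,Y_j,a}$, and gives a set of $\mu$-measure at least $\eta$ on which none of the relevant polynomials vanishes. Removing from it the $s$ sets appearing in \eqref{bad}, we are left with a set of measure at least $\eta-4r\delta=\eta/2$ on which
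$$\mu(\gamma;q)\le\mu(\gamma;p_1\cdots p_s)\le\prod_jY_j^{-n+\theta}\le(q/q_0)^{-n+\theta}.$$
Hence $B(T)$ occupies at least $(\eta/2)(q/q_0)^{n-\theta}\ge q^{n-\varepsilon}$ classes mod $q$. Since $T\le(n/\omega+\varepsilon)\log q$, the conclusion holds for $q$.

\medskip
It remains to count the $q$ for which \eqref{good} fails. A prime $q$ fails only if it is bad for $1$, so there are $O(X^{1-\theta/n}\log X)$ such primes. Now consider all $q$. There are $O(X^{1-\tau})$ with a repeated $p_j$. If $p_j$ is bad for $d_j$, write $q=up_j$. Given $u\le X^{1-\tau}$, there are at most $2^r$ possibilities for $d_j$, and $p_j$ lies in $(X/2u,X/u]$. The number of such $q$ is therefore
$$\ll_{\tau,\varepsilon}\sum_{u\le X^{1-\tau}}(X/u)^{1-\theta/n}\log X\ll_\varepsilon X^{1-\tau\theta/n}\log X.$$
Finally,
$$\sum_{q\le X}\log q_0\le X\sum_{p\le X^\tau}\frac{\log p}{p-1}\ll\tau X\log X$$
for large $X$, with an absolute constant, so $q_0>X^\theta$ for $O(\tau X/\theta)$ values of $q$. The conclusion for a given $q$ does not involve $\tau$, so we may let $\tau\to0$.
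\end{proof}

To close the remaining gap of $q^\varepsilon$ we use expansion, in the following form.

\begin{teo}[Salehi Golsefidy--Varj\'u {\cite[Theorem 1]{SV}}]\label{expansion}
Let $S\subseteq\SL_m(\Z)$ be a finite symmetric set containing $1$ and generating a group $\Gamma$ whose Zariski closure has perfect identity component. There is $0<\lambda<1$ such that, for every squarefree $q$, the operator of averaging over $S$ has norm at most $\lambda$ on the functions of mean zero in $L^2(\Gamma_q)$.
\end{teo}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varepsilon'>0$ be small and let $q$ be a large squarefree integer satisfying the conclusion of Theorem \ref{volume} for $\varepsilon'$. Then $|\Gamma_q|\ge q^{n-\varepsilon'}$, and by \eqref{size} the reduction $E$ of $B((n/\omega+\varepsilon')\log q)$ has density $\alpha\ge q^{-2\varepsilon'}$ in $\Gamma_q$. Let $\beta$ be the density of the complement $E'$ of $S^kE$. If $\mathcal{M}$ is the averaging operator, then
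$$0=\langle\mathcal{M}^k\mathbf{1}_E,\mathbf{1}_{E'}\rangle\ge\alpha\beta-\lambda^k\sqrt{\alpha\beta},$$
so that $\beta\le\lambda^{2k}/\alpha$. This is at most $q^{-\varepsilon'}$ for some $k=O(\varepsilon'\log q)$. Every element of $S^kE$ has a lift of length at most $(n/\omega+O(\varepsilon'))\log q$, with an implied constant independent of $\varepsilon'$. If $\varepsilon'$ is small enough, this is at most $(1+\varepsilon)\omega^{-1}\log|\Gamma_q|$.
\end{proof}

\section{Sieving and multiplying in $G$}\label{lemmas}

\subsection{The larger sieve on $G$}

Lemma \ref{sieve} is an inverse theorem for the larger sieve, of the kind proved by Helfgott and Venkatesh \cite{HV} and by Walsh \cite{W1,W2}: bad distribution modulo many primes is accounted for by a hypersurface. We need a version in which the degree is comparable to the size of the primes and the bad primes are sparse. As in \cite{HV}, we use the determinant method of Bombieri and Pila \cite{BP}, in the $p$-adic form of Heath-Brown \cite{HB}.

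\begin{proof}[Proof of Lemma \ref{sieve}]
Let $\mathcal{V}$ be the space of polynomials of degree at most $Y$, and let $N\asymp Y^n$ be its dimension. Choose nonzero elements of $\mathcal{V}$ one after another, each vanishing on a set of measure greater than $\delta$ on which none of the previous ones vanishes, for as long as this is possible. We stop after at most $1/\delta$ steps. Let $P$ be their product, which is nonzero since $G$ is irreducible, and let $\Omega=\{P\ne0\}$. Every nonzero element of $\mathcal{V}$ vanishes on a subset of $\Omega$ of measure at most $\delta$. We may assume $\mu(\Omega)>3\delta$, as otherwise there is nothing to prove.

\medskip
We now choose random points $x_1,\dots,x_N$. Given $x_1,\dots,x_{i-1}$, take a nonzero $f_i\in\mathcal{V}$ vanishing at all of them, and draw $x_i$ from $\mu$ conditioned on $\Omega\cap\{f_i\ne0\}$. Fix a basis of $\mathcal{V}$ consisting of monomials and let $\Delta$ be the determinant whose $i$th row lists their values at $x_i$. The matrix $(f_j(x_i))$ is triangular with nonzero diagonal, so $\Delta$ is a nonzero integer, and
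\begin{equation}\label{upper}
\sum_p\ord_p\Delta\ll\log|\Delta|\le N\log N+NY\log H\ll NY\log H.
\end{equation}

\medskip
Discard the finitely many primes at which $G$ is not smooth. For any other prime $p$, the points of $G(\Z_p)$ in a given residue class are of the form $\phi(pz)$, where $z\in\Z_p^n$ and $\phi$ is a tuple of power series over $\Z_p$. The corresponding rows have the form $\sum_{e}p^{|e|}z^ec_e$, where $e$ runs over multi-indices and the vectors $c_e\in\Z_p^N$ depend only on the class. The $j$th smallest value of $|e|$ is at least $j^{1/n}-1$. So the exterior product of $h$ rows from the same class has valuation at least $\frac12h^{1+1/n}-h$, and these contributions to $\ord_p\Delta$ add up over different classes.

\medskip
Suppose the conclusion of the lemma fails for $p$. There are at most $Y^{n-\theta}$ classes mod $p$ of measure at least $Y^{-n+\theta}$. Let $N_p$ be the number of $x_i$ lying in them. By H\"older's inequality,
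$$\ord_p\Delta\ge\tfrac12N_p^{1+1/n}Y^{-1+\theta/n}-N.$$
Each $x_i$ lies in one of these classes with probability at least $3\delta-\delta$, whatever the previous points are. Thus $\mathbb{E}N_p\ge2\delta N$, and by Jensen's inequality $\mathbb{E}\ord_p\Delta\gg_\delta NY^{\theta/n}$ for large $Y$. Summing over these primes and comparing with \eqref{upper} gives the result.
\end{proof}

\subsection{Products without cancellation}

To prove Lemma \ref{blocks} we separate elements of the ball by elements of a fixed finite set, chosen so that norms multiply. This device is due to Abels, Margulis and Soifer \cite{AMS}, and was applied to counting by Quint \cite{Quint}. Its use for us is that a product without cancellation nearly determines its factors. We write $\sigma_1(x)\ge\dots\ge\sigma_m(x)$ for the singular values of $x$, so that $\|\wedge^ix\|=\sigma_1(x)\cdots\sigma_i(x)$.

\begin{lema}\label{decode}
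Let $x\in\SL_m(\Z)$, $\alpha_1,\dots,\alpha_m>0$ and $C\ge1$. There are $O_C(1)$ factorizations $x=ay$ in $\SL_m(\Z)$ such that, for all $i$,
$$C^{-1}\alpha_i\le\sigma_i(a)\le C\alpha_i,\qquad\sigma_i(x)\le C\sigma_i(a)\sigma_i(y).$$
\end{lema}

\begin{proof}
Let $u_1,\dots,u_m$ be an orthonormal basis of eigenvectors of $xx^{T}$, in decreasing order of eigenvalue, and let $E_i$ be the span of $u_i,\dots,u_m$. The map $x^T=y^Ta^T$ multiplies volumes on $E_i$ by $\prod_{j\ge i}\sigma_j(x)$. The map $y^T$ multiplies volumes on any subspace of that dimension by at least $\prod_{j\ge i}\sigma_j(y)$. Therefore the product of the singular values of $a^T|_{E_i}$ is $O_C(\prod_{j\ge i}\sigma_j(a))$. By interlacing, these singular values are at least $\sigma_i(a),\dots,\sigma_m(a)$ respectively, so the largest is $O_C(\sigma_i(a))$. In particular $|a^Tu_i|\ll_C\alpha_i$.

Let $Q$ be the matrix with columns $u_i/\alpha_i$. We have shown that $a^TQ$ is bounded. Its determinant has absolute value $\prod\alpha_i^{-1}\asymp_C1$, so its inverse is bounded too. If $x=a'y'$ is another such factorization, then $a^T(a'^T)^{-1}=(a^TQ)(a'^TQ)^{-1}$ is a bounded integer matrix, which leaves $O_C(1)$ possibilities.
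\end{proof}

\begin{proof}[Proof of Lemma \ref{blocks}]
Let $s$ be the dimension of the space of polynomials of degree at most $m$. Since $\Gamma$ is dense in the irreducible variety $G$, we can construct, one point at a time, arbitrarily large finite sets $F\subseteq\Gamma$ such that the evaluations at any $s$ points of $F$ are linearly independent on this space. A nonzero polynomial of degree at most $m$, even with real coefficients, then vanishes at fewer than $s$ points of $F$.

\medskip
Decompose each $\wedge^i\R^m$, $1\le i\le m$, into irreducible real representations of $G$, and let $\mathcal{R}$ be the list of all the summands. Fix $F$ as above with $|F|\ge2sK|\mathcal{R}|/\eta$. If $\rho\in\mathcal{R}$ and $v,w$ are nonzero endomorphisms of its space, then by irreducibility $v\rho(g)w$ is not identically zero on $G$. So it cannot vanish at $s$ points of $F$. By compactness there is $c>0$ such that, for all $\rho,v,w$,
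\begin{equation}\label{align}
\|v\rho(f)w\|\ge c\|v\|\|w\|\qquad\text{for all but at most $s$ elements }f\in F.
\end{equation}

\medskip
For $a\in B(t)$ we have $1\le\|\rho(a)\|\le e^{O(t)}$, the lower bound because $\det\rho=1$. By the pigeonhole principle there are numbers $L_\rho$ and a set $A\subseteq B(t)$, with $|A|\ge|B(t)|t^{-O(1)}$, such that $L_\rho\le\|\rho(a)\|\le2L_\rho$ for all $a\in A$ and $\rho\in\mathcal{R}$. Let $\nu$ be the law of $af$, where $a\in A$ and $f\in F$ are uniform and independent. It is supported on $B(t+O(1))$, and conditioning on $a$ shows that it satisfies (a).

\medskip
Given a tuple $(a_1,f_1,\dots,a_k,f_k)$, put $x_{k+1}=1$ and $x_j=a_jf_jx_{j+1}$. Call the tuple \emph{aligned} if
$$\|\rho(x_j)\|\ge c\|\rho(a_j)\|\|\rho(x_{j+1})\|$$
for all $j\le k$ and all $\rho$. By \eqref{align}, a random tuple fails to be aligned with probability at most $sk|\mathcal{R}|/|F|\le\eta/2$.

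For an aligned tuple, $\|\rho(x_j)\|\asymp L_\rho^{k-j+1}$, with constants independent of $t$. Let $L_i$ be the largest $L_\rho$ among the summands of $\wedge^i\R^m$, put $L_0=1$, and let $\alpha_i=L_i/L_{i-1}$. Taking maxima over the summands, we find
$$\sigma_i(a_j)\asymp\alpha_i,\qquad\sigma_i(f_jx_{j+1})\asymp\alpha_i^{k-j},\qquad\sigma_i(x_j)\asymp\alpha_i^{k-j+1}.$$
By Lemma \ref{decode}, $x_j$ determines $a_j$ up to $O(1)$ possibilities, and so also $f_j$ and $x_{j+1}$. Hence each value of $x_1$ comes from $O(1)$ aligned tuples, and $\nu^{*k}(E)\le\eta/2+O(|E||A|^{-k})$, as required.
\end{proof}

\section{The proof of Proposition \ref{zero}}\label{proofzero}

Suppose that a polynomial vanishes at many products $b_1\cdots b_K$. By varying the outer factors we obtain equations for each shorter product of consecutive factors. We want to find such a product, only slightly shorter, which is an isolated solution of its equations, since isolated solutions can be counted by B\'ezout's theorem. We shall follow the directions in which the solution set extends as factors are added at one end and removed at the other. This will show that these directions span an invariant subspace of $\g$.

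\medskip
Let $W\subseteq G$ be a closed set defined over $\Q$ and let $b\in W(\Q)$. The tangent cone of $Wb^{-1}$ at $1$ is the set of common zeros in $\g\otimes\C$ of the leading forms at $1$ of the functions vanishing on $Wb^{-1}$. Its dimension is the dimension of $W$ at $b$. Its linear span is stable under the automorphisms of $\C$, so it is the complexification of a subspace of $\g$, which we call $L(W,b)$. Clearly
\begin{equation}\label{rules}
L(W,b)\subseteq L(W',b)\ \text{ if }W\subseteq W',\qquad L(uWv,ubv)=\Ad(u)L(W,b)
\end{equation}
for $u,v\in G(\Q)$. Moreover, $L(W,b)=0$ exactly when $b$ is isolated in $W$.

\medskip
At a singular point of a hypersurface, $L$ may be all of $\g$. As in polynomial proofs of the joints theorem (see \cite{GuthKatz}), we deal with this by differentiating. Write $Z_s(P)$ for the set of points of $G$ at which $P$ vanishes to order at least $s$. It is cut out by the left invariant derivatives of $P$ of order less than $s$, whose degrees are at most that of $P$. Put
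$$\mathcal{S}=\{\lceil(1+1/n)^j\rceil:j=0,1,2,\dots\}.$$

\begin{lema}\label{cone}
Let $P$ be a nonzero polynomial of degree at most $D$ vanishing at $b\in G(\Q)$. There is $s\in\mathcal{S}$, with $s=O(D)$, such that $b\in Z_s(P)$ and $L(Z_s(P),b)\ne\g$.
\end{lema}

\begin{proof}
After a translation we may assume $b=1$. Let $w\ge1$ be the order of $P$ at $1$, so $w=O(D)$, and let $\Phi$ be its leading form, a nonzero form of degree $w$ on $\g$. Let $s$ be the largest element of $\mathcal{S}$ not exceeding $w$. Then $s>w/(1+1/n)>(1-1/n)w$.

If $j<s$ and $\xi_1,\dots,\xi_j\in\g$, the function $\xi_1\cdots\xi_jP$ vanishes on $Z_s(P)$, and $\partial_{\xi_1}\cdots\partial_{\xi_j}\Phi$ is either zero or its leading form. Hence $\Phi$ vanishes to order at least $s$ at every point of the tangent cone of $Z_s(P)$. Suppose this cone contains a basis of $\g\otimes\C$, and let $y_1^{e_1}\cdots y_n^{e_n}$ be a monomial of $\Phi$ in the corresponding coordinates. The vanishing at the $i$th basis vector gives $w-e_i\ge s$. Summing over $i$, we get $(n-1)w\ge ns$, a contradiction.
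\end{proof}

Let $(b_i)$ be elements of $G(\Q)$ indexed by a finite set of integers $\Lambda$. For $I\subseteq\Lambda$ we write $b_I$ for the product of the $b_i$, $i\in I$, in increasing order of the indices, with $b_\emptyset=1$. We write $U<I$ if every element of $U$ is less than every element of $I$.

The next lemma is the heart of the argument. Ramsey's theorem enters in order to make a function of a sliding window constant, much as in the work of Alon and Feldheim \cite{AF}.

\begin{lema}\label{slide}
For every $K>n$ there is $R_0$ with the following property. Let $|\Lambda|\ge R_0$, and suppose that no $n^2$ of the maps $\Ad(b_i)$, $i\in\Lambda$, have a common invariant subspace other than $0$ and $\g$. For each $J\subseteq\Lambda$ of size $K$, let $Z_J\ni b_J$ be a closed subset of $G$ defined over $\Q$, with $L(Z_J,b_J)\ne\g$. For nonempty $I\subseteq\Lambda$ of size at most $K$, put
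\begin{equation}\label{W}
W_I=\bigcap_{U,V}b_U^{-1}\,Z_{U\cup I\cup V}\,b_V^{-1},
\end{equation}
where $U,V$ run over the possibly empty subsets of $\Lambda$ with $U<I<V$ and $|U|+|I|+|V|=K$, and an empty intersection means $G$. Then there is $I$ with $K-n\le|I|\le K$ such that $b_I$ is an isolated point of $W_I$.
\end{lema}

\begin{proof}
Note that $b_I\in W_I$, and write $L_I=L(W_I,b_I)$. Suppose $|I|<K$. It is immediate from \eqref{W} that $b_iW_I\subseteq W_{\{i\}\cup I}$ if $\{i\}<I$, and that $W_Ib_j\subseteq W_{I\cup\{j\}}$ if $I<\{j\}$. By \eqref{rules},
\begin{equation}\label{mono}
\Ad(b_i)L_I\subseteq L_{\{i\}\cup I},\qquad L_I\subseteq L_{I\cup\{j\}}.
\end{equation}

\medskip
Apply Ramsey's theorem once for each size $k\in[K-n,K]$. If $R_0$ is large enough, we obtain $\Lambda'\subseteq\Lambda$ of size $2K+n^2$ such that, for each of these $k$, the dimension of $L_I$ takes a single value $h_k$ on the $k$-element subsets of $\Lambda'$. Since $W_J=Z_J$ when $|J|=K$, we see from \eqref{mono} that
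$$0\le h_{K-n}\le\dots\le h_K\le n-1.$$
Hence $h_k=h_{k+1}$ for some $K-n\le k<K$. For subsets of $\Lambda'$ of this size the inclusions \eqref{mono} are equalities. So whenever $i_0<\dots<i_k$ lie in $\Lambda'$,
\begin{equation}\label{shift}
L_{\{i_0,\dots,i_{k-1}\}}=L_{\{i_0,\dots,i_k\}}=\Ad(b_{i_0})L_{\{i_1,\dots,i_k\}}.
\end{equation}

\medskip
Using \eqref{shift} $k$ times, we get $L_I=\Ad(b_I)L_{I'}$ for all $k$-element subsets $I<I'$ of $\Lambda'$. Take for $I$ the first $k$ elements of $\Lambda'$, and let $\Lambda''$ consist of the others. It follows that $L_{I'}$ is one and the same subspace $L$ for all $k$-element subsets $I'$ of $\Lambda''$. Now \eqref{shift}, applied inside $\Lambda''$, shows that $\Ad(b_i)L=L$ for every $i\in\Lambda''$ except possibly the last $k$. There are at least $n^2$ such indices and $L\neq\g$, so $L=0$. Thus $b_{I'}$ is isolated in $W_{I'}$ for every $k$-element subset $I'$ of $\Lambda''$.
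\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
Take $R_0$ from Lemma \ref{slide}. Choose $R$ so that every colouring of the $K$-element subsets of $\{1,\dots,R\}$ with $r$ colours admits a monochromatic set of size $R_0$, and let $\eta=2^{-R}/(n^2+3)$. Suppose the conclusion is false, and let $b_1,\dots,b_R$ be independent with law $\nu$. We exclude three events.

\medskip
The first is that, for some $J$ of size $K$, we have $P_{j,b_J\bmod d_j}(b_J)\ne0$ for all $j$. By assumption its probability is at most $2^R\eta$.

\medskip
The second is that some $n^2$ of the $\Ad(b_i)$ have a common invariant subspace other than $0$ and $\g$. Let $\mathcal{A}$ be the linear span of $\Ad(G(\Q))$, which has dimension at most $n^2$. By (a), $\Ad(b_i)$ lies in a given proper subspace of $\mathcal{A}$ with probability at most $\eta$. Revealing them one at a time, we see that any given $n^2$ of these maps span $\mathcal{A}$ with probability at least $1-n^2\eta$. In that case they have no such invariant subspace. So this event has probability at most $2^Rn^2\eta$.

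\medskip
For the third, let $K-n\le|I|\le K$ and consider all the sets
\begin{equation}\label{candidates}
\bigcap_{U,V}b_U^{-1}\,Z_{s_{U,V}}\big(P_{j,\,b_Uab_V}\big)\,b_V^{-1}.
\end{equation}
Here we choose an index $j$, a class $a\in G_{d_j}$ and a set $\Lambda\supseteq I$. The pair $(U,V)$ runs as in \eqref{W}, and each $s_{U,V}$ is any of the $O(\log3D_j)$ elements of $\mathcal{S}$ allowed by Lemma \ref{cone}. Let $E_I$ be the set of points which are isolated in at least one of the sets \eqref{candidates}. Each of these sets has $O(D_j^n)$ isolated points, so
$$|E_I|\ll_{R}\sum_j|G_{d_j}|\,D_j^n(\log3D_j)^{2^R}.$$
Thus $|E_I|\le M$ if $C$ is large enough. The set $E_I$ depends only on the $b_i$ with $i\notin I$, so by (b) the probability that $b_I\in E_I$ is at most $\eta$. The third event is that this happens for some $I$, and it has probability at most $2^R\eta$.

\medskip
By the choice of $\eta$, there is an outcome in which none of the three events occurs. Colour each $J$ of size $K$ by an index $j$ with $P_{j,b_J\bmod d_j}(b_J)=0$, and let $\Lambda$ be a set of size $R_0$ all of whose $K$-element subsets have the same colour $j$. For each such subset $J$, let $Z_J=Z_s(P_{j,b_J\bmod d_j})$, with $s$ given by Lemma \ref{cone} at the point $b_J$. Lemma \ref{slide} yields a set $I$ with $K-n\le|I|\le K$ such that $b_I$ is isolated in $W_I$. But $W_I$ is one of the sets \eqref{candidates}, with $a$ the class of $b_I$. Hence $b_I\in E_I$, which is a contradiction.
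\end{proof}

\section{Limits of optimal lifting}\label{examples}

We saw in the introduction that the radius in Theorem \ref{main} is best possible. The next two examples show that the theorem does not extend to all semisimple groups, or to all elements of $\Gamma_q$.

\begin{ej}
Let $\Gamma'$ and $\Gamma''$ be free subgroups of $\SL_2(\Z)$ of ranks $2$ and $3$. Give $\Gamma=\Gamma'\times\Gamma''\subseteq\SL_4(\Z)$ the length function which is the maximum of the word lengths in free generators. Then $\omega=\log15$ and $|\Gamma_p|\asymp p^6$ for large $p$. To cover most of $\Gamma_p$, a ball must cover most of the first factor, which requires a radius of at least $(3-o(1))\log p/\log3$. This exceeds $6\log p/\log15$ by a constant factor.
\end{ej}

\begin{ej}
Take $\Gamma=\SL_m(\Z)$ with the matrix norm, so that almost every element of $\Gamma_q$ has a lift of norm at most $q^{1+1/m+o(1)}$. Kamber and Varj\'u \cite{KV} showed that there are nevertheless elements all of whose lifts have norm at least $q^{2-o(1)}$.
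\end{ej}

\section{Further results and questions}\label{further}

\subsection{Balls of any radius}

The same arguments give two statements about a single ball.

\begin{teo}\label{balls}
Let $0<\varepsilon<1$ and let $T$ be sufficiently large.
\begin{enumerate}[(i)]
\item No nonzero polynomial of degree at most $|B(T)|^{(1-\varepsilon)/n}$ vanishes on $B(T)$.
\item The ball $B(T)$ occupies at least $|B(T)|^{1-\varepsilon}$ residue classes mod $p$ for all but $O(|B(T)|^{1/n})$ primes $p$.
\end{enumerate}
\end{teo}

\begin{proof}
Let $Y=\lceil|B(T)|^{(1-\varepsilon/2)/n}\rceil$, fix $K>2n/\varepsilon$ and take $r=1$. Construct $\mu=\nu^{*K}$ on $B(T)$ as in the proof of Theorem \ref{volume}. By \eqref{growth}, condition (b) holds with $M=Y^{n+c}$ for some $c>0$. So Proposition \ref{zero}, with $d_1=1$, shows that any nonzero polynomial of degree $O(Y)$ is nonzero on a set of measure at least $\eta$. This gives (i). Apply it to the polynomial of Lemma \ref{sieve}, with $\delta=\eta/6$ and $\theta=\varepsilon/2$. It follows that $B(T)$ occupies at least $(\eta/2)Y^{n-\theta}$ classes for all but $O(Y^{1-\theta/n}T)$ primes, which gives (ii).
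\end{proof}

The exponent $1/n$ is sharp in both parts. Any $N$ points of $G(\Q)$ lie on a hypersurface of degree $O(N^{1/n})$, and by \eqref{size} every large prime below $|B(T)|^{(1-2\varepsilon)/n}$ is an exception in (ii).

\subsection{Moduli which are not squarefree}

Theorem \ref{volume} holds for almost all integers, and squarefreeness was used only in Theorem \ref{expansion}. Thus Theorem \ref{main} holds for almost all integers $q$ whenever $\Gamma$ is known to expand modulo every integer. For $G=\SL_m$ this expansion is a theorem of Bourgain and Varj\'u \cite{BV}. For other $\Q$-simple groups, see He and de Saxc\'e \cite{HS}.

\subsection{What remains open}

It is natural to ask whether Theorem \ref{main} holds for every large $q$. Our method cannot show this, since \eqref{upper} limits the number of bad primes but does not rule out any particular one. It also does not prove cutoff for the random walk on $\Gamma_q$. For that one would need the product in Proposition \ref{zero} to escape with probability close to $1$, whereas Ramsey's theorem gives only a small positive probability.

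\end{document}
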